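\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}

\let\eps=\varepsilon
\let\phi=\varphi
\def\PP{\mathbb P}
\def\FF{\mathbb F}
\def\cB{\mathcal B}
\def\cH{\mathcal H}
\def\cK{\mathcal K}
\def\cL{\mathcal L}
\def\cT{\mathcal T}
\newcommand{\RK}{R_{\mathrm{ind}}^{K_r}}
\newcommand{\RT}{R_{\mathrm{ind}}^{\Delta}}
\newcommand{\indto}{\xrightarrow{\mathrm{ind}}}

\begin{document}
\title{Coloring cliques in graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\RK(F;q)$ be the least order of a graph in which every $q$-coloring of the $r$-cliques leaves an induced copy of $F$ whose $r$-cliques have one color. We prove that $\RK(F;q)\le R^{(r)}(2n;q)^{12}$ for every graph $F$ on $n\ge r$ vertices, where $R^{(r)}$ is the classical $r$-uniform Ramsey number. This confirms a conjecture of Basu, R\"odl and Sales for every $r$. In particular, for triangles we obtain a doubly exponential bound for all graphs, where a triply exponential bound was known for graphs with edge-disjoint triangles. The host graph is explicit. We also give sharp or nearly sharp bounds for some classes of graphs.
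\end{abstract}
\maketitle

\section{Introduction}

We write $[N]=\{1,\dots,N\}$ and denote by $X^{(r)}$ the family of $r$-subsets of a set $X$. For an $r$-uniform hypergraph (an $r$-graph) $\cH$, the \emph{Ramsey number} $R(\cH;q)$ is the least $N$ such that each $q$-coloring of $[N]^{(r)}$ contains a monochromatic copy of $\cH$. When $\cH$ is complete on $n$ vertices, we denote this number by $R^{(r)}(n;q)$. Put $t_0(x)=x$ and $t_{i+1}(x)=2^{t_i(x)}$. The bounds of Erd\H{o}s and Szekeres \cite{ES35} and of Erd\H{o}s and Rado \cite{ER52} state that for all $r,q\ge2$ there is $c=c(r,q)$ with
\begin{align}\label{eq:ER}
R^{(r)}(n;q)\le t_{r-1}(cn).
\end{align}
For $q\ge4$, the stepping-up construction of Erd\H{o}s and Hajnal (see \cite{GRS90}) gives a lower bound of the same form.

\medskip
The induced Ramsey theorem \cite{D75,EHP75,R73} provides, for each graph $F$, a host graph in which every coloring of the edges leaves a monochromatic induced copy of $F$. Erd\H{o}s conjectured that for two colors $2^{cn}$ vertices suffice, where $n=|V(F)|$. After work of Kohayakawa, Pr\"omel and R\"odl \cite{KPR98}, Fox and Sudakov \cite{FS08}, and Conlon, Fox and Sudakov \cite{CFS12}, this was proved by Arag\~ao, Campos, Dahia, Filipe and Marciano \cite{ACDFM25}. Nenadov \cite{N26} found a second proof, which also gives the off-diagonal bound. Both proofs use random hosts. For colorings of the edges of $r$-graphs with $r\ge3$, an induced version of \eqref{eq:ER} is due to Conlon, Dellamonica, La Fleur, R\"odl and Schacht \cite{CDFRS17}.

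\medskip
Our subject is the version in which the host is a graph and its cliques are colored. For a graph $G$, let $\cK_r(G)$ be the $r$-graph on $V(G)$ formed by the $r$-cliques of $G$. We write
\begin{align*}
G\indto (F)^{K_r}_q
\end{align*}
if each $q$-coloring of $\cK_r(G)$ leaves an induced copy of $F$ in $G$ whose $r$-cliques have the same color. Such graphs $G$ exist by theorems of Deuber \cite{Deuber75} and of Ne\v{s}et\v{r}il and R\"odl \cite{NR75}. We denote their least order by $\RK(F;q)$, or by $\RT(F;q)$ when $r=3$. A coloring of all $r$-subsets of $V(G)$ restricts to $\cK_r(G)$, and so
\begin{align}\label{eq:lower}
R(\cK_r(F);q)\le \RK(F;q).
\end{align}

\medskip
Basu, R\"odl and Sales \cite{BRS24} began the quantitative study of these numbers. Their main theorem is that
\begin{align*}
\RT(F;2)\le 2^{2^{2^{40n}}}
\end{align*}
whenever $F$ has $n$ vertices and $\cK_3(F)$ is \emph{linear}, meaning that no two triangles share an edge. They conjectured \cite[Conjecture~7.1]{BRS24} that $\RK(F;2)\le t_{r-1}(cn)$ for every graph $F$ on $n$ vertices, with $c=c(r)$. The case $r=2$ is the theorem of \cite{ACDFM25}. We know of no progress for $r\ge 3$. Our main result proves the conjecture for all $r$ and any number of colors.

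\begin{thm}\label{thm:main}
Let $n\ge r\ge2$ and $q\ge2$. Every graph $F$ on $n$ vertices satisfies
\begin{align*}
\RK(F;q)\le 2^{8n}R^{(r)}(2n;q)^4\le R^{(r)}(2n;q)^{12}.
\end{align*}
In particular, $\RK(F;q)\le t_{r-1}(cn)$ for some $c=c(r,q)$.
\end{thm}

Thus $\RT(F;2)\le 2^{2^{cn}}$ for every $F$. By \eqref{eq:lower}, the maximum of $\RK(F;q)$ over $n$-vertex graphs lies between $R^{(r)}(n;q)$ and $R^{(r)}(2n;q)^{12}$. Hence it has the same tower height as the classical Ramsey number, also for $q\in\{2,3\}$ and $r\ge3$, where that height is unknown. For $r=q=2$ we get a short new proof of the conjecture of Erd\H{o}s, with an explicit host on $2^{24n}$ vertices. The explicit hosts of \cite{CFS12} have $2^{cn\log n}$ vertices.

The second result is a converse to \eqref{eq:lower} for each individual graph.

\begin{thm}\label{thm:each}
Let $n\ge r\ge2$ and $q\ge2$. Every graph $F$ on $n$ vertices satisfies
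\begin{align*}
\RK(F;q)\le q^2\big(4^nR(\cK_r(F);q)\big)^{2n}.
\end{align*}
\end{thm}

For the graphs in the main theorem of \cite{BRS24} we can say more. With four or more colors, we determine the top exponent up to logarithmic factors.

\begin{thm}\label{thm:linear}
For every $q\ge2$ there is $C>0$ such that every graph $F$ on $n\ge3$ vertices with $\cK_3(F)$ linear satisfies
\begin{align*}
\RT(F;q)\le 2^{2^{C\sqrt n\log n}}.
\end{align*}
On the other hand, there is $c>0$ such that for every large $n$ one of these graphs satisfies $\RT(F;4)\ge 2^{2^{c\sqrt n/\log n}}$.
\end{thm}

Finally, let $\cB_n$ consist of the $n$-vertex graphs whose vertex set splits into a set inducing a triangle-free graph and an independent set. For $F\in\cB_n$, the bound $\RT(F;2)\le 2^{2^{cn\log n}}$ was proved in \cite[Theorem~1.2]{BRS24}. The correct order is a single exponential.

\begin{thm}\label{thm:bipartite}
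For fixed $q\ge2$, the maximum of $\RT(F;q)$ over $F\in\cB_n$ is $2^{\Theta(n^2)}$. The same holds for the maximum over $n$-vertex graphs of chromatic number at most $s$, for each fixed $s\ge3$.
\end{thm}

Section~\ref{sec:outline} outlines the argument and defines the host graph. In Section~\ref{sec:many} we find many monochromatic cliques in it, and in Section~\ref{sec:main} we deduce Theorems~\ref{thm:main} and~\ref{thm:each}. Theorems~\ref{thm:linear} and~\ref{thm:bipartite} are proved in Sections~\ref{sec:linear} and~\ref{sec:bipartite}.

\section{Proof Outline and Notation}\label{sec:outline}

\subsection{Sketch of the Proof of Theorem \ref{thm:main}}
The starting point is that a non-edge of $F$ lies in no clique of $F$. If all vertices except the two ends of a non-edge have been embedded, then the coloring restricts these two ends separately, so their possible images form a product set. In a pseudorandom host, about half of the pairs in a large product set are non-edges. This is the mechanism of the usual counting lemma. Zhong, Kashima and Mao \cite[Section~2]{ZKM26} applied it in this way to the non-edges alone, for colorings of edges. Its error term is additive, and this leads to a power of the Ramsey number that grows with $n$. To obtain a fixed power we proceed in three steps.
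\begin{enumerate}[label=\upshape(\Roman*)]
\item\label{I} We use a pseudorandom host that has very large cliques. Ramsey's theorem inside these cliques gives many monochromatic, say blue, cliques on almost $2n$ vertices (Lemma~\ref{lem:many}).
\item\label{II} We add $n-1$ spare vertices to $F$, joined to each other and to all of $F$, and count blue homomorphic copies of each induced subgraph of the new graph. We choose the subgraph that maximizes a weighted count, much as one passes to a spread family in \cite{ALWZ21}. A spare vertex can take over the role of any missing vertex of $F$ (Lemma~\ref{lem:exchange}), so the maximizer can be taken to contain all of $F$.
\item\label{III} By maximality, deleting vertices makes the count much smaller. This lets us impose the non-edges of $F$ with a small \emph{relative} error (Lemma~\ref{lem:embedding}).
\end{enumerate}

\subsection{Notation}
We abbreviate $I\setminus\{u\}$ and $I\cup\{v\}$ to $I-u$ and $I+v$, and the pair $\{u,v\}$ to $uv$. For $d\ge1$, let $V=\FF_2^d\times\FF_2^d$ and $N=|V|=4^d$, and consider the symplectic form
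\begin{align*}
\langle (a,b),(a',b')\rangle=a\cdot b'+a'\cdot b\in\FF_2 .
\end{align*}
The host graph $G_d$ has vertex set $V$, and distinct $x,y$ are adjacent if $\langle x,y\rangle=0$. Since $\langle x,x\rangle=0$, we have $\langle x,y\rangle=1$ exactly when $x$ and $y$ are distinct and non-adjacent. For an $r$-graph $\cH$ on $k$ vertices, we set
\begin{align*}
Q(\cH;q)=q\,2^{\binom{k+1}{2}}R(\cH;q)^k .
\end{align*}

\section{Many Monochromatic Cliques in the Host Graph}\label{sec:many}

In this section we carry out step \ref{I}.

\subsection{Properties of $G_d$}
The pseudorandomness of $G_d$ is an instance of Lindsey's lemma on Hadamard matrices.

\begin{lemma}\label{lem:lindsey}
For all $X,X'\subseteq V$,
\begin{align*}
\Big|\sum_{x\in X}\sum_{y\in X'}(-1)^{\langle x,y\rangle}\Big|\le 2^{d-1}\big(|X|+|X'|\big).
\end{align*}
\end{lemma}

\begin{proof}
The form is non-degenerate, so the rows of the matrix $\big((-1)^{\langle x,y\rangle}\big)_{x,y\in V}$ are orthogonal. Each row has length $2^d$, so the sum is at most $2^d\sqrt{|X||X'|}$ in absolute value. Now apply the inequality of arithmetic and geometric means.
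\end{proof}

For every symmetric $d\times d$ matrix $M$ over $\FF_2$, the set $\{(a,Ma):a\in\FF_2^d\}$ is a clique of $G_d$. The next lemma shows that these cliques are well distributed.

\begin{lemma}\label{lem:matrix}
Let $a_1,\dots,a_i\in\FF_2^d$ be linearly independent and let $b_1,\dots,b_i\in\FF_2^d$. If $M$ is a uniformly random symmetric matrix, then
\begin{align*}
\PP(Ma_j=b_j\text{ for all }j\in[i])\le 2^{-di+\binom i2}.
\end{align*}
\end{lemma}

\begin{proof}
Let $P$ be an invertible matrix whose first columns are $a_1,\dots,a_i$. Then $P^{\mathsf T}MP$ is again a uniformly random symmetric matrix. The event prescribes its first $i$ columns, and these contain $di-\binom i2$ independent entries.
\end{proof}

\subsection{Counting monochromatic copies}
Let $\cH$ be an $r$-graph with vertex set $W$, and fix a coloring $\chi:\cK_r(G_d)\to[q]$. For $I\subseteq W$ and $\gamma\in[q]$, let $A_\gamma(I)$ be the number of injections $I\to V$ whose image is a clique of $G_d$ and which send every edge of $\cH[I]$ to an $r$-clique of color $\gamma$.

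\begin{lemma}\label{lem:many}
If $|W|=k$, then there are $\gamma\in[q]$ and $I\subseteq W$ with
\begin{align*}
A_\gamma(I)\ge \frac{N^{|I|}\,2^{d(k-|I|)}}{Q(\cH;q)}.
\end{align*}
\end{lemma}

\begin{proof}
Let $R=R(\cH;q)$. Choose a symmetric matrix $M$ and vectors $a_1,\dots,a_R\in\FF_2^d$ independently and uniformly at random, and put $x_j=(a_j,Ma_j)$. Any two distinct vertices among the $x_j$ are adjacent. Give $e\in[R]^{(r)}$ the color $\chi(\{x_j:j\in e\})$ if these $r$ vertices are distinct, and color $1$ otherwise. By the choice of $R$, some injection $f:W\to[R]$ sends all edges of $\cH$ to sets of one color $\gamma$. Choose $I\subseteq W$ so that $(a_{f(w)})_{w\in I}$ is a basis of the span of $(a_{f(w)})_{w\in W}$. Then
\begin{enumerate}[label=\upshape(\alph*)]
\item\label{ev:a} the vectors $a_{f(w)}$ with $w\in I$ are linearly independent, and the map $w\mapsto x_{f(w)}$ on $I$ is counted by $A_\gamma(I)$;
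\item\label{ev:b} the vectors $a_{f(w)}$ with $w\in W\setminus I$ lie in their span.
\end{enumerate}
There are at most $q\,2^kR^k$ triples $(\gamma,I,f)$. Hence, for some fixed triple, \ref{ev:a} and \ref{ev:b} hold together with probability at least $(q\,2^kR^k)^{-1}$.

Let $i=|I|$. By Lemma~\ref{lem:matrix}, the map $w\mapsto x_{f(w)}$ agrees on $I$ with a given map whose first components are linearly independent with probability at most $2^{-di}\cdot2^{-di+\binom i2}=N^{-i}2^{\binom i2}$. Conditioned on \ref{ev:a}, the probability of \ref{ev:b} is $2^{(i-d)(k-i)}$. Since $\binom i2+i(k-i)\le\binom k2$, we obtain
\begin{align*}
\frac1{q\,2^kR^k}\le A_\gamma(I)\,N^{-i}\,2^{-d(k-i)}\,2^{\binom k2},
\end{align*}
which is the required inequality.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:each}}\label{sec:main}

All our upper bounds come from one statement. Call two distinct vertices of an $r$-graph \emph{twins} if exchanging them is an automorphism.

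\begin{definition}[$m$-extension]
Let $m\ge0$. An $r$-graph $\cH$ is an \emph{$m$-extension} of a graph $F$ if $V(F)\subseteq V(\cH)$, every $r$-clique of $F$ is an edge of $\cH$, and every vertex of $F$ has at least $m$ twins in $V(\cH)\setminus V(F)$.
\end{definition}

\begin{thm}\label{thm:general}
Let $r,q\ge2$, let $\cH$ be an $m$-extension of a graph $F$ on $n$ vertices, and let $Q=Q(\cH;q)$. If $2^{(d-2n)(m+1)}>Q$, then $G_d\indto(F)^{K_r}_q$. Consequently,
\begin{align}\label{eq:general}
\RK(F;q)\le 2^{4n+2}\,Q^{2/(m+1)}.
\end{align}
\end{thm}

For the next two subsections, fix $F$, $\cH$ and $d$, and suppose that some of the $r$-cliques of $G_d$ are blue. Let $W=V(\cH)$, and let $D=V(F)^{(2)}\setminus E(F)$ be the set of non-edges of $F$.

\subsection{Admissible maps}
We first count maps on which the pairs in $D$ impose no condition.

\begin{definition}[Admissible map]\label{def:adm}
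Let $I\subseteq W$. A map $\phi:I\to V$, not necessarily injective, is \emph{admissible} if
\begin{enumerate}[label=\upshape(\arabic*)]
\item it sends every pair in $I^{(2)}\setminus D$ to an edge of $G_d$, and
\item it sends every edge of $\cH[I]$ that contains no pair of $D$ to a blue $r$-clique.
\end{enumerate}
We denote the number of admissible maps on $I$ by $Z(I)$, so that $Z(\emptyset)=1$.
\end{definition}

\begin{lemma}\label{lem:exchange}
Let $I\subseteq W$. If $v\in V(F)\setminus I$ and $u\in I\setminus V(F)$ are twins in $\cH$, then $Z(I-u+v)\ge Z(I)$.
\end{lemma}

\begin{proof}
Let $\tau$ be the transposition of $u$ and $v$. It maps $I'=I-u+v$ onto $I$ and edges of $\cH[I']$ to edges of $\cH[I]$. If $S\subseteq I'$ contains no pair of $D$, then neither does $\tau(S)$, because $u$ lies in no pair of $D$. Hence $\phi\mapsto\phi\circ\tau$ is an injection from the admissible maps on $I$ to those on $I'$.
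\end{proof}

\subsection{Embedding Lemma}
The following lemma is step \ref{III}.

\begin{lemma}[Embedding Lemma]\label{lem:embedding}
Let $L=2^{d+2n}$. Suppose that $V(F)\subseteq I\subseteq W$, that $Z(I)>0$, and that
\begin{align}\label{eq:stable}
Z(J)\le L^{|J|-|I|}Z(I)\qquad\text{for all }J\subseteq I.
\end{align}
Then $G_d$ contains an induced copy of $F$ whose $r$-cliques are all blue.
\end{lemma}

\begin{proof}
For $J\subseteq I$ and $E\subseteq D\cap J^{(2)}$, let $\Phi(J,E)$ be the set of admissible maps $\phi$ on $J$ such that $\langle\phi(u),\phi(v)\rangle=1$ for all $uv\in E$. Put
\begin{align*}
Y(J,E)=2^{|E|}|\Phi(J,E)|\qquad\text{and}\qquad z_j=L^{j-|I|}Z(I).
\end{align*}
Note that $Y(J,\emptyset)=Z(J)\le z_{|J|}$. We prove by induction on $|J|$ that
\begin{align}\label{eq:claim}
|Y(J,E)-Z(J)|\le \tfrac12 z_{|J|}\qquad\text{for all }E\subseteq D\cap J^{(2)}.
\end{align}
If $|J|\le1$, then $E=\emptyset$ and there is nothing to prove. Let $|J|\ge2$. We estimate the effect of adding one pair $uv\in (D\cap J^{(2)})\setminus E$ to a set $E\subseteq D\cap J^{(2)}$.

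Let $E_u$ and $E_v$ be the sets of pairs in $E$ that avoid $u$ and $v$, respectively. For a map $\psi:J-u-v\to V$, define
\begin{align*}
X_\psi&=\{x\in V:\ \psi\cup\{u\mapsto x\}\in\Phi(J-v,E_v)\},\\
X'_\psi&=\{y\in V:\ \psi\cup\{v\mapsto y\}\in\Phi(J-u,E_u)\}.
\end{align*}
Since $uv\in D\setminus E$, none of the conditions defining $\Phi(J,E)$ involves both $u$ and $v$. The extensions of $\psi$ in $\Phi(J,E)$ therefore correspond exactly to the pairs $(x,y)\in X_\psi\times X'_\psi$. Such an extension lies in $\Phi(J,E+uv)$ if and only if $\langle x,y\rangle=1$. Hence
\begin{align*}
Y(J,E+uv)-Y(J,E)=-2^{|E|}\sum_\psi\ \sum_{x\in X_\psi}\sum_{y\in X'_\psi}(-1)^{\langle x,y\rangle}.
\end{align*}
We have $\sum_\psi|X_\psi|=|\Phi(J-v,E_v)|$ and $|E|-|E_v|\le n-1$, and likewise for $u$. Lemma~\ref{lem:lindsey} and the induction hypothesis now give
\begin{align*}
|Y(J,E+uv)-Y(J,E)|&\le 2^{d-1}\,2^{n-1}\big(Y(J-v,E_v)+Y(J-u,E_u)\big)\\
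&\le 2^{d+n-2}\cdot 3z_{|J|-1}=3\cdot2^{-n-2}z_{|J|}.
\end{align*}
Every subset of $D\cap J^{(2)}$ is reached from $\emptyset$ in at most $\binom n2\le 2^{n-1}$ such steps. The total change is at most $\frac38z_{|J|}$, which proves \eqref{eq:claim}.

Taking $J=I$ and $E=D$, we get $Y(I,D)\ge Z(I)/2>0$. Let $\phi\in\Phi(I,D)$. It sends edges of $F$ to edges, and non-edges of $F$ to pairs of distinct non-adjacent vertices, so its restriction to $V(F)$ is an induced embedding. Each $r$-clique of $F$ is an edge of $\cH$ containing no pair of $D$, so its image is blue.
\end{proof}

\subsection{Completing the proofs}
It remains to carry out step \ref{II}.

\begin{proof}[Proof of Theorem \ref{thm:general}]
Let $k=|W|$, $L=2^{d+2n}$ and $\kappa=N/L=2^{d-2n}$. By assumption $\kappa^{m+1}>Q$, and in particular $\kappa>1$. Given a $q$-coloring of $\cK_r(G_d)$, Lemma~\ref{lem:many} provides a color, which we call blue, and a set $I_0\subseteq W$. The maps counted in that lemma are admissible, and $2^d\ge\kappa$. Therefore
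\begin{align*}
\frac{Z(I_0)}{L^{|I_0|}}\ge\frac{\kappa^{|I_0|}\,2^{d(k-|I_0|)}}{Q}\ge\frac{\kappa^k}{Q}>\kappa^{k-m-1}.
\end{align*}
Among the sets $I\subseteq W$ that maximize $Z(I)L^{-|I|}$, choose one with $|I\cap V(F)|$ as large as possible. Since $Z(I)\le N^{|I|}$, we have $\kappa^{|I|}>\kappa^{k-m-1}$, and so $|W\setminus I|\le m$.

Suppose that some $v\in V(F)$ is not in $I$. Then $W\setminus I$ cannot also contain $m$ twins of $v$, so $v$ has a twin $u\in I\setminus V(F)$. By Lemma~\ref{lem:exchange}, the set $I-u+v$ is also a maximizer, and it contains more vertices of $F$. This contradiction shows that $V(F)\subseteq I$. Maximality gives $Z(I)>0$ and \eqref{eq:stable}, so Lemma~\ref{lem:embedding} yields the required copy of $F$.

The least $d$ satisfying the hypothesis has $2^{d-2n}\le 2Q^{1/(m+1)}$, which gives \eqref{eq:general}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
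Let $R=R^{(r)}(2n;q)$. We first check that $R\ge q$ and $R\ge2^n$. As $2\le r\le n$, we have $\binom{2n}r\ge n(2n-1)$. In a random $q$-coloring of $[q]^{(r)}$, the expected number of monochromatic $2n$-sets is at most $q^{2n+1-n(2n-1)}<1$. In a random $2$-coloring of $[2^n]^{(r)}$ it is at most $2^{n+1}/(2n)!<1$. Both inequalities follow.

The complete $r$-graph $\cH$ on $V(F)$ and $n-1$ further vertices is an $(n-1)$-extension of $F$, and
\begin{align*}
Q(\cH;q)\le q\,2^{n(2n-1)}R^{2n-1}\le 2^{n(2n-1)}R^{2n}.
\end{align*}
By \eqref{eq:general},
\begin{align*}
\RK(F;q)\le 2^{4n+2}\cdot2^{4n-2}R^4=2^{8n}R^4\le R^{12}.
\end{align*}
The last assertion follows from \eqref{eq:ER}, since $t_{r-1}(x)^{12}\le t_{r-1}(12x)$ for $x\ge1$.
\end{proof}

When $r=q=2$ we have $R\le 4^{2n}$ and $Q(\cH;2)<2^{10n^2}$, so $G_{12n}$ is a host for all graphs on $n$ vertices.

\begin{proof}[Proof of Theorem \ref{thm:each}]
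The $r$-graph $\cK_r(F)$ is a $0$-extension of $F$. By \eqref{eq:general},
\begin{align*}
\RK(F;q)\le q^2\,2^{n^2+5n+2}R(\cK_r(F);q)^{2n},
\end{align*}
and $n^2+5n+2\le4n^2$ for $n\ge2$.
\end{proof}

\section{Proof of Theorem \ref{thm:linear}}\label{sec:linear}

\subsection{The upper bound}
Let $K^{(3)}_s(n)$ be the $3$-graph with $s$ classes of size $n$ whose edges are the triples meeting three different classes. We use the following bound. It comes from the argument of Erd\H{o}s \cite{E64} and is proved in Appendix~\ref{app:blowup}.

\begin{lemma}\label{lem:blowup}
If $s\ge3$ and $\rho=R^{(3)}(s;q)$, then $R(K^{(3)}_s(n);q)\le \rho sn^2(q\rho^s)^{n^s}$.
\end{lemma}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:linear}]
Since $\cK_3(F)$ is linear, every neighborhood in $F$ induces a graph of maximum degree at most one, which is $2$-colorable. As long as the remaining graph has a vertex of degree at least $\sqrt n$, we color its neighborhood with two new colors and delete that neighborhood. This happens at most $\sqrt n$ times, and what is left can be colored greedily with $\lceil\sqrt n\,\rceil$ colors. So $F$ is $s$-colorable for $s=\lceil4\sqrt n\,\rceil$, and hence $\cK_3(F)\subseteq K_s^{(3)}(n)$. Lemma~\ref{lem:blowup} and \eqref{eq:ER} give
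\begin{align*}
\log\log R(\cK_3(F);q)=O(s\log n)=O(\sqrt n\log n),
\end{align*}
and Theorem~\ref{thm:each} completes the proof.
\end{proof}

\subsection{The lower bound}
We use the stepping-up coloring, which was applied to other sparse hypergraphs in \cite{CFS09,BHS25}. The graph $F$ comes from the next lemma, proved in Appendix~\ref{app:random} by the deletion method of Krivelevich \cite{K95}.

\begin{lemma}\label{lem:random}
For every large $n$ there is a random graph $F$ on $[n]$ such that $\cK_3(F)$ is always linear and, for every $\cT\subseteq[n]^{(3)}$,
\begin{align*}
\PP(\cK_3(F)\cap\cT=\emptyset)\le 2\exp\Big(-\frac{|\cT|}{160\,n^{3/2}}\Big).
\end{align*}
\end{lemma}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:linear}]
Let $n$ be large, and put
\begin{align*}
s=\lceil10^4\sqrt n\ln n\rceil,\qquad h=\Big\lfloor\frac n{16s}\Big\rfloor,\qquad \ell=\lfloor e^{(h-1)/16}\rfloor .
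\end{align*}
Fix $\theta:[\ell]^{(2)}\to\{0,1\}$ such that every $h$-subset of $[\ell]$ contains at least $\frac14\binom h2$ pairs of each color. By Hoeffding's inequality, a random $\theta$ fails with probability at most $2\binom\ell he^{-h(h-1)/16}\le2/h!<1$.

We color the triples of $\{0,1\}^\ell$ with four colors. Given a triple, let $\alpha$ be the first coordinate on which it is not constant. One member $x$ differs there from the other two, and those two first differ in some coordinate $\beta>\alpha$. The color of the triple is $(x_\alpha,\theta(\alpha\beta))\in\{0,1\}^2$. We show that, with positive probability, the graph $F$ from Lemma~\ref{lem:random} is such that this coloring has no monochromatic copy of $\cK_3(F)$. By \eqref{eq:lower}, this gives $\RT(F;4)>2^\ell$, which suffices because $h=\Theta(\sqrt n/\log n)$.

Consider an injection $f:[n]\to\{0,1\}^\ell$, and give each triple of $[n]$ the color of its image. Put $S_0=[n]$. While $|S_{j-1}|>n/2$, let $\delta_j$ be the first coordinate that is not constant on $f(S_{j-1})$. It splits $S_{j-1}$ into two parts $U_j$ and $S_j$, named so that $|U_j|\le|S_j|$. Let $\eps_j$ be its value on $f(U_j)$. The process ends with \emph{blocks} $U_1,\dots,U_b$, coordinates $\delta_1<\dots<\delta_b$, and a set $S=S_b$ with $n/4<|S|\le n/2$. By the definition of the coloring,
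\begin{enumerate}[label=\upshape(\roman*)]
\item\label{t1} a triple with one vertex in $U_j$ and two in $S$ has first component $\eps_j$;
\item\label{t2} a triple with two vertices in $U_j$ and one in $S$ has first component $1-\eps_j$;
\item\label{t3} for $i<j$, a triple meeting $U_i$, $U_j$ and $S$ has second component $\theta(\delta_i\delta_j)$.
\end{enumerate}
The blocks cover at least $n/2$ vertices, so one of two cases holds. In each case we define families $\cT_0,\cT_1\subseteq[n]^{(3)}$ such that no color appears in both.

\smallskip
\emph{Case 1: the blocks of size greater than $s$ cover at least $n/4$ vertices.} For $\eps\in\{0,1\}$, let $\cT_\eps$ consist of the triples in \ref{t1} and \ref{t2} with first component $\eps$. A block with $|U_j|>s$ contributes at least
\begin{align*}
\min\Big\{|U_j|\binom{|S|}2,\ \binom{|U_j|}2|S|\Big\}\ge\frac{s|U_j||S|}2
\end{align*}
triples to each family, so $|\cT_\eps|\ge sn^2/32$. The families depend only on the blocks and the values $\eps_j$. As $f$ varies, at most $2(2n)^n$ families therefore arise in this case. By Lemma~\ref{lem:random}, the probability that $\cK_3(F)$ misses one of them is at most
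\begin{align*}
4(2n)^n\exp\big(-s\sqrt n/5120\big)=o(1).
\end{align*}

\emph{Case 2: the union $U$ of the blocks of size at most $s$ has at least $n/4$ vertices.} Let $\cT_\eps$ consist of the triples in \ref{t3} with second component $\eps$. Choose a uniformly random $2h$-subset of $U$. The expected number of its pairs that lie within a block is at most $\binom{2h}2\frac{4s}n\le h/2$. So with probability at least $1/2$ it has at most $h$ such pairs, and hence meets at least $h$ blocks. In that event, at least $\frac14\binom h2$ of its pairs join two blocks $U_i\ne U_j$ with $\theta(\delta_i\delta_j)=\eps$. The proportion of pairs of this kind in $U^{(2)}$ is thus at least $\frac18\binom h2/\binom{2h}2\ge1/40$, and
\begin{align*}
|\cT_\eps|\ge\frac1{40}\binom{|U|}2|S|\ge\frac{n^3}{6000}.
\end{align*}
The families are determined by labeling the vertices of each $U_j$ with $\delta_j$ and those of $S$ with $0$. Hence at most $2(\ell+1)^n=\exp(o(n^{3/2}))$ families arise in this case. By Lemma~\ref{lem:random}, the probability that $\cK_3(F)$ misses one of them is again $o(1)$.

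\smallskip
Thus, with probability $1-o(1)$, the $3$-graph $\cK_3(F)$ meets both $\cT_0$ and $\cT_1$ for every $f$, and so none of its copies is monochromatic.
\end{proof}

\section{Proof of Theorem \ref{thm:bipartite}}\label{sec:bipartite}

For the second part of the theorem we need a result of Conlon, Fox and Sudakov.

\begin{thm}[{\cite[Theorem 2]{CFS11}}]\label{thm:CFS}
For all $s\ge3$ and $q\ge2$ there is $c=c(s,q)$ such that $R(K_s^{(3)}(n);q)\le2^{cn^2}$ for every $n$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:bipartite}]
By \eqref{eq:general}, the upper bounds follow once we find an $(n-1)$-extension $\cH$ of $F$ with $O(n)$ vertices and $R(\cH;q)\le2^{O(n^2)}$.

Let $F\in\cB_n$, with $V(F)$ split into a set $A$ inducing no triangle and an independent set $B$. Each triangle of $F$ has two vertices in $A$ and one in $B$. Add $n-1$ new vertices to each of $A$ and $B$, obtaining $A'$ and $B'$, and let $\cH$ consist of all triples with two vertices in $A'$ and one in $B'$. This is an $(n-1)$-extension of $F$, and $|A'|,|B'|\le2n$.

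To bound $R(\cH;q)$, let $\rho=R^{(2)}(2n;q)=2^{O(n)}$. Take disjoint sets $X$ and $X'$ of sizes $\rho$ and $2nq\binom\rho{2n}$, and $q$-color the triples of their union. Each $y\in X'$ induces a coloring of $X^{(2)}$, in which a pair $e$ gets the color of $e+y$. This coloring has a monochromatic $2n$-set. Some $2n$ vertices of $X'$ give the same set and the same color, and this yields a monochromatic copy of $\cH$. Hence $R(\cH;q)\le|X|+|X'|=2^{O(n^2)}$.

If $F$ is $s$-colorable, add $n-1$ new vertices to each of its $s$ color classes, and let $\cH$ consist of the triples meeting three different classes. This is an $(n-1)$-extension of $F$ contained in $K_s^{(3)}(2n)$, so Theorem~\ref{thm:CFS} applies.

For the lower bounds, let $F$ be a complete tripartite graph on $n$ vertices with parts of size at least $h=\lfloor n/3\rfloor$. It belongs to both families, and $\cK_3(F)$ contains $K_3^{(3)}(h)$. A random $2$-coloring of the triples of $N_0$ points has at most $N_0^{3h}2^{1-h^3}$ monochromatic copies of $K_3^{(3)}(h)$ in expectation. Therefore $R(\cK_3(F);q)\ge2^{(h^3-1)/(3h)}$, and \eqref{eq:lower} completes the proof.
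\end{proof}

\section{Concluding remarks}

The argument $2n$ in Theorem~\ref{thm:main} can be lowered at the cost of a larger power. Applying \eqref{eq:general} to a complete $r$-graph on $n+m$ vertices, where $0\le m\le n$, gives
\begin{align*}
\RK(F;q)\le q^2\big(2^nR^{(r)}(n+m;q)\big)^{O(n/(m+1))}.
\end{align*}
We have not been able to keep the power bounded when $m=0$. More generally, one can ask whether the power in Theorem~\ref{thm:each} needs to grow with $n$.

\begin{problem}
Given $r$ and $q$, is there a constant $C$ such that $\RK(F;q)\le\big(2^nR(\cK_r(F);q)\big)^C$ for every graph $F$ on $n$ vertices?
\end{problem}

The lower bound in Theorem~\ref{thm:linear} uses four colors, and we do not know whether it holds with two. By Theorem~\ref{thm:each}, this is now a question about ordinary Ramsey numbers of linear $3$-graphs.

\appendix

\section{Proof of Lemma \ref{lem:blowup}}\label{app:blowup}

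\begin{proof}
Let $\eta=1/(q\rho^s)$ and $w=sn^2\eta^{-n^s}$. Take $\rho$ disjoint sets of size $w$ and $q$-color the triples of their union. Every transversal of these sets contains a monochromatic $s$-set. By averaging, there are a color and $s$ of the sets, say $V_1,\dots,V_s$, such that at least an $\eta$-fraction of the tuples in $V_1\times\dots\times V_s$ are monochromatic in that color. Call these tuples \emph{good}.

Draw $n$ vertices from each of $V_1,\dots,V_j$ and one vertex from each remaining $V_i$, all independently and uniformly. Let $p_j$ be the probability that every transversal tuple of drawn vertices is good. Then $p_0\ge\eta$. Conditioning on the vertices drawn outside $V_j$ and applying Jensen's inequality gives $p_j\ge p_{j-1}^n$. Hence $p_s\ge\eta^{n^s}$. For $j=s$, some vertex is drawn twice with probability at most $s\binom n2/w<\eta^{n^s}$. So in some outcome all vertices are distinct and all transversal tuples are good, which gives a monochromatic $K_s^{(3)}(n)$.
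\end{proof}

\section{Proof of Lemma \ref{lem:random}}\label{app:random}

\begin{proof}
Let $\cL_0$ contain each triple of $[n]$ independently with probability $p=n^{-3/2}/20$. An \emph{obstruction} consists either of two triples sharing two vertices, or of three triples $xyz'$, $yzx'$, $zxy'$ on six distinct vertices. Choose a maximal family of obstructions in $\cL_0$, no two of which share a triple, and delete all their triples. The remaining $3$-graph $\cL$ has no obstruction, and in particular it is linear.

Let $F$ be the graph of pairs covered by $\cL$. A triangle of $F$ that is not in $\cL$ would have its sides covered by three different triples of $\cL$. By linearity, these would form an obstruction of the second kind. Hence $\cK_3(F)=\cL$.

Fix a nonempty $\cT\subseteq[n]^{(3)}$ and let $\mu=p|\cT|$. Each triple lies in at most $3n$ obstructions of the first kind and at most $3n^3$ of the second. So for large $n$, the expected number $\nu$ of obstructions in $\cL_0$ that contain a member of $\cT$ satisfies
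\begin{align*}
\nu\le\mu(3np+3n^3p^2)\le\mu/100 .
\end{align*}
If $\cL\cap\cT=\emptyset$, then either $|\cL_0\cap\cT|\le\mu/2$, or $\cL_0$ contains $j=\lceil\mu/6\rceil$ such obstructions, no two of which share a triple. By Chernoff's inequality, the first event has probability at most $e^{-\mu/8}$. Obstructions with no common triple appear independently, so, as in \cite{ET90}, the second event has probability at most
\begin{align*}
\frac{\nu^j}{j!}\le\Big(\frac{e\nu}j\Big)^j\le\Big(\frac{6e}{100}\Big)^j\le e^{-\mu/6}.
\end{align*}
The sum of the two bounds is at most $2e^{-\mu/8}$, as required.
\end{proof}

\end{document}
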